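\documentclass[11pt,oneside]{report}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\tB}{\widetilde{\mathfrak{B}}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\gr}{\operatorname{gr}}

\title{Multiple Dirichlet Series for Affine Weyl Groups\\ over Global Function Fields}
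\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $W$ be an affine Weyl group and $F$ a global function field of any genus. We study the multiple Dirichlet series over $F$ whose $p$-parts are the axiomatic ones for characters of order $n$, with arbitrary conditions imposed at a finite set of places. We prove that these series continue meromorphically to the whole interior of the Tits cone, with poles along real roots only. All affine types are allowed, with any $n\geq 2$ in the simply-laced types and any $n\geq5$ in the others. In the quadratic simply-laced case we also prove the functional equations and show that the domain is optimal, which extends the main theorem of Whitehead's thesis from $\F_q(t)$ to all function fields over $\F_q$. The continuation does not use functional equations or residues. We realize the numerator of the series as the cohomology of a Koszul complex of sheaves, and show that this cohomology is small.
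\end{abstract}

\tableofcontents

\chapter{Introduction}

\section{Motivations}

The purpose of this paper is to continue affine Weyl group multiple Dirichlet series to the boundary of the Tits cone over an arbitrary global function field. When the Weyl group is finite, the functional equations carry the region of absolute convergence far enough to give continuation everywhere \cite{CG,FF}. When it is affine, they leave a strip next to the boundary untouched. The fourth moment of quadratic L-functions, which corresponds to $\widetilde D_4$, is governed by poles in the closure of this strip.

Bucur and Diaconu \cite{BD} gave the first affine example. Whitehead \cite[Theorem 2.1.5]{W1}, using axioms of Diaconu and Pa\c{s}ol \cite{DP}, constructed a canonical quadratic series over $\F_q(t)$ for each simply-laced affine type other than $\widetilde A_{2m}$. Writing $\alpha_0$ for the minimal imaginary root and $|\alpha_0|$ for its height, he continued it to $|\x^{\alpha_0}|<q^{-|\alpha_0|}$. The largest possible domain is
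\begin{equation}
\Omega=\{\x : |\x^{\alpha_0}|<q^{-|\alpha_0|/2}\}.
\end{equation}
Whitehead reached $\Omega$ in type $\widetilde A$ \cite{W1,W2}, and Diaconu, Pa\c{s}ol and Popa reached it in type $\widetilde D_4$ \cite{DPP}. Sawin \cite{Saw} constructed the axiomatic series for characters of any order from perverse sheaves, and Sawin and Whitehead \cite{SW} proved their functional equations. For series built from Chinta--Gunnells averages, continuation to smaller regions is known for all symmetrizable root systems \cite{LZ,PW}.

The results which reach $\Omega$ concern the untwisted series over $\F_q(t)$. That series is determined by its functional equations up to one power series in $\x^{\alpha_0}$, which can be read off from a residue. After twisting, or in higher genus, there are many undetermined series and the local-to-global principle fails. Higher genus is proposed as a problem in \cite[\S1.3]{W1}, and both cases are discussed as open in \cite{DPP}; see also \cite{PW} for twists.

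\section{Methods and Main Results}

Let $F$ be a function field over $\F_q$, $S$ a finite set of places, and $n$ a divisor of $q-1$. In Chapter 2 we attach series $Z_\ba(\x)$ to these data and an affine root system, where $\ba$ records conditions at $S$. The main theorem (\ref{main}) states that
\begin{equation}
Z_\ba(\x)\prod_{\alpha\text{ positive real}}\bigl(1-\lambda_\alpha\x^{n_\alpha\alpha}\bigr)
\end{equation}
is holomorphic on $\Omega$, for constants $\lambda_\alpha$ that do not depend on $F$, $S$ or $\ba$. It also bounds this product exponentially in the genus and in $\deg S$. In particular there are no poles along imaginary roots inside $\Omega$. Such poles were expected in \cite[\S5.2]{W1}; their absence for $\widetilde D_4$ over $\F_q(t)$ was shown in \cite{DPP}. As an application, the weighted fourth moment formula of \cite{DPP}, with its infinitely many secondary terms, holds in every genus (Corollary \ref{moment}).

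The coefficients of $Z_\ba$ are traces of Frobenius on cohomology groups whose dimensions grow subexponentially. Deligne's bound would therefore give convergence on $\Omega$ if these groups lay near the middle degree. They do not, because each real root contributes a polynomial generator in degree two. These generators are the source of the poles, and the proof removes them.

The first tool is the Nichols algebra, which describes the relevant sheaves by work of Bezrukavnikov, Finkelberg and Schechtman \cite{BFS} and of Kapranov and Schechtman \cite{KS}. We factor it by slopes. Baumann \cite[\S2]{Ba} gives this factorization for ordinary bialgebras. We then construct one class of degree two for each real root. Such classes are familiar in finite type \cite{GK,MPSW}, where they come from the central subalgebra of De Concini and Kac \cite{DK}.

The second tool is a Koszul complex of sheaves in which each class acts at its own point of the curve. Keeping the points distinct makes the complex easy to construct compatibly with Frobenius. A convex function then separates the roots and reduces the computation of its cohomology to rank one. The idea of taking iterated cones of stabilization maps comes from higher order homological stability \cite{GKRW}. Related topological methods have been applied to counting problems and moments in \cite{ETW,BDPW}.

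\section{Further Directions}

The most desirable statement is the same theorem over every global field. We do not prove it. Our argument rests on Deligne's theorem, and we know no substitute over number fields. Outside the quadratic simply-laced case, we determine only the absolute value of $\lambda_\alpha$, and we do not derive the functional equations over a general $F$; this should be possible from the theory of Kubota series as in \cite{CG}. For indefinite root systems the Betti numbers grow exponentially, and a new idea is needed to reach the boundary.

\section{Background and Notation: Affine Root Systems}

Let $(A_{ij})$ be an indecomposable affine Cartan matrix of size $r$, with Weyl group $W$. Let $\Lambda=\Z^r$ have the basis $e_i$ of simple roots, let $\Lambda^+$ be its nonnegative cone, and let $|\gamma|=\sum\gamma_i$. Choose coprime positive integers $Q_i$ such that $B_{ij}=Q_iA_{ij}$ is symmetric. Write $B$ for the associated bilinear form and $Q(\gamma)=B(\gamma,\gamma)/2$. The form is positive semidefinite with radical $\Z\alpha_0$. The set $\Phi^+$ of positive real roots consists of primitive vectors, and is contained in finitely many progressions $\alpha+\Z_{\geq0}\alpha_0$. Each imaginary root $m\alpha_0$ has multiplicity at most $r-1$ \cite[Chapters 4--8]{Kac}.

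Let $\chi$ be a character of $\F_q^*$ of order $n$. For $\alpha\in\Phi^+$ put $n_\alpha=n/\gcd(n,Q(\alpha))$ and $\alpha^*=n_\alpha\alpha$, and put $n_i=n_{e_i}$. The lattice $\bigoplus\Z n_ie_i$ is $W$-stable, so it contains every $\alpha^*$. We assume throughout that
\begin{equation}\label{nondeg}
n_i>-A_{ij}\qquad\text{for all }i\neq j.
\end{equation}
This is a nondegeneracy condition, since the residue symbols detect $A_{ij}$ only modulo $n_i$. It holds for all $n\geq2$ in the simply-laced types, and for all $n\geq5$ in every type.

We fix a prime $\ell\nmid q$ and identify $\overline{\mathbb Q}_\ell$ with $\C$. Our reference for perverse sheaves and weights is \cite{BBD}.

\chapter{The Series and its Coefficients}

\section{Definition of the Series}

We first recall the $p$-parts. For $\gamma\in\Lambda^+$, let $\A^{(\gamma)}$ be the space of tuples of monic polynomials $g_i$ of degree $\gamma_i$. Let $\jmath$ be the inclusion of the open set where $g_1\cdots g_r$ is squarefree. With $N_g(h)$ denoting the product of the values of $h$ at the roots of $g$, set
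\begin{equation}\label{G}
G_\gamma=\prod_iN_{g_i}(g_i')^{Q_i}\prod_{i<j}N_{g_j}(g_i)^{B_{ij}}.
\end{equation}
Let $\LL_\gamma$ be the Kummer sheaf of $\chi(G_\gamma)$, tensored with the sign character of the permutations of the roots. Let $K_\gamma=\jmath_{!*}\LL_\gamma[|\gamma|]$. For a finite extension $\kappa$ of $\F_q$, let $h_\gamma(\kappa)$ be the trace of the Frobenius of $\kappa$ on the stalk of $K_\gamma[-|\gamma|]$ at the origin $(t^{\gamma_i})$. By \cite{Saw}, these give the unique prime power coefficients satisfying the axioms. When $n=2$, $q\equiv1\bmod4$ and the root system is simply-laced, $h_\gamma(\kappa)$ is the coefficient $H(p^{\gamma_1},\ldots,p^{\gamma_r})$ of \cite{W1} at a prime with residue field $\kappa$.

Let $C$ be a smooth, projective, geometrically connected curve of genus $g$ over $\F_q$, with function field $F$. Let $S$ be a nonempty finite set of places, $U=C\setminus S$, and $F_S=\prod_{v\in S}F_v$. As usual we take $S$ large enough that some differential $\omega$ has no zeroes or poles on $U$, and we fix $\omega$. Put
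\begin{equation}
b=2g+\deg S-1.
\end{equation}

We sum over tuples of pairs $(E_i,f_i)$, where $E_i$ is an effective divisor on $U$, $f_i\in F^*/F^{*n_i}$, and $\ord_pf_i\equiv\ord_pE_i\bmod n_i$ for all $p\in U$. At a place $p\in U$, let $\kappa_p$ be the residue field, $\varpi$ a uniformizer, and $\chi_p$ the composite of $\chi$ with the norm from $\kappa_p$. Put $\gamma=(\ord_pE_i)_i$, and write $f_i=u_i\varpi^{\gamma_i}$ modulo $n_i$th powers, with $u_i$ a unit. Define
\begin{equation}\label{Hp}
H_p=(-1)^{(\deg p-1)|\gamma|}\,\chi_p\Bigl(\prod_i(u_i\,d\varpi/\omega)^{Q_i\gamma_i}\prod_{i<j}u_i^{B_{ij}\gamma_j}\Bigr)\,h_\gamma(\kappa_p).
\end{equation}
Independence of $\varpi$ is shown in the next section. The product $H=\prod_pH_p$ is the twisted multiplicative extension of the $p$-parts; for squarefree coprime divisors it is the usual product of normalized Gauss sums and residue symbols. For $\ba=(a_i)$ with $a_i\in F_S^*/F_S^{*n_i}$, let
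\begin{equation}
Z_\ba(\x)=\sum_{\substack{(E_i,f_i)\\ f_i\in a_iF_S^{*n_i}}}H(\mathbf E,\mathbf f)\,x_1^{\deg E_1}\cdots x_r^{\deg E_r}=\sum_{\dd\in\Lambda^+}c_\dd\,\x^\dd.
\end{equation}

Suppose $U=\A^1$, $\omega=dt$ and $q\equiv1\bmod 4$. Summing over the classes $a_i=t^{k_i}$ gives a sum over monic polynomials, and we recover the series of \cite{W1,Saw}. In general the span of the $Z_\ba$ is closed under twisting the $i$th variable by characters of order dividing $n_i$ unramified on $U$, since by reciprocity such a twist is a function of $a_i$.

\begin{thm}\label{main}
Assume \eqref{nondeg}. There are constants $\lambda_\alpha$ for $\alpha\in\Phi^+$, depending only on $q$, $\chi$ and the root system, with $|\lambda_\alpha|=q^{1+|\alpha^*|/2}$, for which the following hold. Let
\begin{equation}
D(\x)=\prod_{\alpha\in\Phi^+}(1-\lambda_\alpha\x^{\alpha^*}).
\end{equation}
\begin{enumerate}
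\item[(a)] For all $F$, $S$, $\omega$ and $\ba$, the power series $D(\x)Z_\ba(\x)$ converges absolutely on $\Omega$. Hence $Z_\ba$ is meromorphic on $\Omega$, with at most simple poles along the zeroes of $D$.
\item[(b)] On each compact subset of $\Omega$ we have $|DZ_\ba|\leq c^{\,2g+\deg S}$, with $c$ independent of $F$, $S$, $\omega$ and $\ba$.
\item[(c)] Suppose that $n=2$, $q\equiv1\bmod4$, the root system is simply-laced, and $\operatorname{Pic}(U)=0$. Then $\lambda_\alpha=q^{|\alpha|+1}$, the vector $(Z_\ba)$ satisfies a group $W$ of functional equations, and the boundary of $\Omega$ is a natural boundary for it.
\end{enumerate}
\end{thm}

The series for $U$ is a finite sum of series for $U\setminus\{p\}$, each multiplied by the terms of the $p$-part in a congruence class of $\gamma$. So meromorphy on $\Omega$ persists if finitely many $p$-parts are replaced by other functions of $\x^{\deg p}$ meromorphic on $\Omega$, such as twisted Chinta--Gunnells averages \cite{PW}.

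\section{The Coefficients as Traces of Frobenius}\label{traces}

In positive genus the residue symbols are not the trace function of a sheaf of rank one on the space of divisors, so we pass to a cover. The Heisenberg local systems of \cite{BFS} play the same role.

Let $J$ be the Picard scheme of line bundles on $C$ trivialized along $S$. Represent $a_i$ by an element of $F_S^*$. Let $\mathcal A_i\in J(\F_q)$ be the line bundle which equals $\mathcal O$ on $U$ and is generated and trivialized by $a_i^{-1}$ at $S$. Let $X_\dd$ be the scheme of tuples $(E_i,L_i)$, where $E_i$ is an effective divisor of degree $d_i$ on $U$, $L_i\in J$, and $L_i^{n_i}=\mathcal A_i(E_i)$. It is either empty or finite \'etale of degree $\prod n_i^b$ over $U^{(\dd)}=\prod\operatorname{Sym}^{d_i}U$.

Over $U$, the bundle $L_i^{n_i}$ has a canonical section with divisor $E_i$. A local generator of $L_i$ turns it into a function $f_i$. On the locus where $\sum E_i$ is reduced, form
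\begin{equation}
G=\prod_iN_{E_i}(df_i/\omega)^{Q_i}\prod_{i<j}N_{E_j}(f_i)^{B_{ij}}.
\end{equation}
Since $n$ divides $n_iQ_i$ and $n_iB_{ij}$, this is canonically a section of the $n$th power of a line bundle. So it has a Kummer sheaf. We tensor with the sign character to obtain $\LL$, and set $K=\jmath_{!*}\LL[|\dd|]$ on $X_\dd$. This is pure of weight $|\dd|$.

Consider a geometric point whose divisors have multiplicities $\gamma_z\in\Lambda^+$ at the points $z\in U$. Local coordinates $t$ at these points identify $X_\dd$, \'etale locally, with $\prod_z\A^{(\gamma_z)}$. Near $z$ we have $f_i=u_ig_i(t)$ with $u_i$ a unit. Therefore
\begin{equation}\label{local}
G=\prod_zw_zG_{\gamma_z},\qquad w_z=\prod_iN_{g_i}(u_i\,dt/\omega)^{Q_i}\prod_{i<j}N_{g_j}(u_i)^{B_{ij}}.
\end{equation}
The $w_z$ are units. So $K$ is locally the external product of the $K_{\gamma_z}$, tensored with the lisse Kummer sheaves of the $w_z$.

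At a rational point, Frobenius permutes the $\deg p$ clusters above a place $p$ cyclically, and the sign character contributes $(-1)^{(\deg p-1)|\gamma|}$. Thus \eqref{local} shows that the trace on $K[-|\dd|]$ is $H(\mathbf E,\mathbf f)$, and the same computation at one place shows that \eqref{Hp} is independent of $\varpi$. Rational points correspond to pairs $(E_i,f_i)$ with $f_i/a_i\equiv1$ at $S$, modulo $n_i$th powers of functions which are $1$ at $S$. Each term of $Z_\ba$ therefore arises from $\prod n_i^{|S|-1}$ points. The trace formula gives
\begin{equation}\label{trace}
c_\dd=(-1)^{|\dd|}\prod_in_i^{1-|S|}\sum_j(-1)^j\operatorname{tr}\bigl(\mathrm{Frob},H^j_c(X_{\dd,\overline\F_q},K)\bigr).
\end{equation}

Next we move to characteristic zero. Lift $C$, $S$ and the $\mathcal A_i$ to the Witt vectors of $\F_q$, with fraction field $L$. The differential $\omega$ need not lift. However, multiplication by $n$ is \'etale on the Picard scheme, so $\omega$ lifts to an isomorphism of $\Omega^1_U$ with the $n$th power of a line bundle. This is all that the definition of $\LL$ requires. So $X_\dd$ and $\LL$ lift.

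\begin{lemma}\label{lift}
The group $M^j_\dd=H^j_c(X_{\dd,\overline L},K)$ is an unramified Galois representation, isomorphic to $H^j_c(X_{\dd,\overline\F_q},K)$. In particular, its weights are at most $|\dd|+j$.
\end{lemma}

\begin{proof}
Push forward to $U^{(\dd)}$, and let $k$ be the affine inclusion into $C^{(\dd)}$. Let $\Psi$ denote nearby cycles. We claim that $\jmath_!\LL$ and $R\jmath_*\LL$ on the generic fiber are taken by $\Psi$ to the corresponding complexes on the special fiber, and that $k_!\Psi\to\Psi k_!$ is an isomorphism on both.

These complexes are direct summands of the direct images of their analogues on $C^{|\dd|}$. Blow up the intersections of the diagonals and of the divisors where a point lies in $S$, in order of increasing dimension. This gives a smooth proper scheme whose boundary is a relative normal crossings divisor. The local system is tame along it by Abhyankar's lemma. Extending by $R\jmath_*$ across some components and by zero across the others gives a locally acyclic complex, compatibly with base change \cite[2.1.11]{SGA}. The claim follows by proper pushforward.

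Since $\Psi$ and $k_!$ are exact on perverse sheaves, both assertions pass to the image $K$ of $\jmath_!\LL[|\dd|]\to R\jmath_*\LL[|\dd|]$. Proper base change now gives the isomorphism, and Deligne's theorem \cite{De} gives the bound.
\end{proof}

\chapter{The Nichols Algebra}

\section{Factorization by Slopes}

Let $v$ be a nonzero element of a field of characteristic zero. By a twisted bialgebra we mean a connected $\Lambda^+$-graded algebra and coalgebra $R$, finite dimensional in each degree, whose coproduct $\Delta$ is multiplicative for the rule
\begin{equation}
(x\otimes y)(x'\otimes y')=v^{B(\deg y,\deg x')}xx'\otimes yy'.
\end{equation}
A composition of $\gamma$ is a sequence $P=(\gamma_1,\ldots,\gamma_l)$ of nonzero elements of $\Lambda^+$ with sum $\gamma$. Put $R_P=R_{\gamma_1}\otimes\cdots\otimes R_{\gamma_l}$, and let $\Delta_P:R_\gamma\to R_P$ be the component of the iterated coproduct. The support of a homogeneous $x$ is the set of degrees of the left factors in $\Delta x$. The support of $xy$ lies in the sum of the supports.

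Fix $\mathbf c\in\R^r$ with coordinates linearly independent over $\mathbb Q$. We draw $\gamma$ as the point $(|\gamma|,\mathbf c\cdot\gamma)$, so that a composition is a polygonal path. The slope $\mu(\gamma)=\mathbf c\cdot\gamma/|\gamma|$ determines the ray of $\gamma$. Put $\phi_\mu(\gamma)=\mathbf c\cdot\gamma-\mu|\gamma|$. Let $R^\mu$ be spanned by the homogeneous $x$ such that $\phi_\mu(\deg x)=0$ and $\phi_\mu\leq0$ on the support of $x$.

\begin{lemma}\label{slopes}
Each $R^\mu$ is a subalgebra. It is a twisted bialgebra under the part of $\Delta$ with both degrees on the ray of slope $\mu$. Multiplication in order of decreasing slope is a linear isomorphism $\bigotimes_\mu R^\mu\to R$. The partial products $R^{>\mu}$ and $R^{\leq\mu}$ are subalgebras.
\end{lemma}

\begin{proof}
The first two assertions follow from coassociativity and the rule for supports. Call a composition concave if its slopes strictly decrease. Let $P$ be concave, and let $x=x_1\cdots x_l$ with $x_k\in R^{\mu(\gamma_k)}_{\gamma_k}$. The support of $x$ lies weakly below $P$. Each vertex of $P$ is a sum of elements of the supports of the $x_k$ in exactly one way. So $\Delta_Px=x_1\otimes\cdots\otimes x_l$, and $\Delta_{P'}x=0$ unless $P'$ lies weakly below $P$. This triangularity gives injectivity.

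Given a homogeneous $x\neq0$, choose a concave $P$ with $\Delta_Px\neq0$ and with the largest area beneath it. Then $\Delta_Px\in\bigotimes_kR^{\mu(\gamma_k)}$. Otherwise some refinement $P'$ with a vertex above $P$ would have $\Delta_{P'}x\neq0$, and its concave hull would contradict the choice of $P$. Subtracting the product of the factors of $\Delta_Px$ and repeating proves surjectivity.

By triangularity, $x\in R^{\leq\mu}$ if and only if $\phi_\mu\leq0$ on its support. Likewise, $x\in R^{>\mu}$ if and only if the maximum of $\phi_\mu$ on its support is attained only at $\deg x$. Both conditions are closed under products.
\end{proof}

Thus the Hilbert series $\Hilb(R^\mu)$ is the factor of $\Hilb(R)$ supported on one ray. A surjection of twisted bialgebras is surjective on each $R^\mu$.

Let $\CC(R)=\bigoplus_PR_P^*$ be the dual of the bar complex, with $R_P^*$ in degree $l$. Its cohomology is $\Ext_R$, the Ext algebra of the trivial module, with product given by concatenation. Call a composition balanced of slope $\mu$ if its sum has slope $\mu$ and $\phi_\mu\geq0$ at every vertex. These compositions are closed under merging adjacent parts and under concatenation. So they index a quotient $\CC^\mu(R)$ of the part of $\CC(R)$ on this ray, which is a differential graded algebra.

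\begin{lemma}\label{balanced}
Restriction $\CC^\mu(R)\to\CC(R^\mu)$ is a multiplicative quasi-isomorphism.
\end{lemma}

\begin{proof}
Multiplicativity is clear. We fix a degree $\gamma$ and argue with the dual complexes. Choose $\nu$ slightly larger than $\mu$, so that no nonzero $\gamma'\leq\gamma$ has slope in $(\mu,\nu]$ and $\phi_\nu$ is injective on these degrees. By Lemma \ref{slopes}, the balanced bar complex has a basis of tensors $[u_1w_1|\cdots|u_lw_l]$ with $u_k\in R^{>\mu}$ and $w_k\in R^{\leq\mu}$. Define the peak of such a tensor to be the point $\deg(u_1w_1\cdots w_{k-1}u_k)$ at which $\phi_\nu$ is largest.

If $w_ku_{k+1}$ is expanded into terms $uw$, then $\phi_\nu(\deg u)$ is at least $0$ and at least $\phi_\nu(\deg w_ku_{k+1})$. Hence the differential does not lower the peak, and we may filter by it. The tensors with peak $0$ have every $u_k=1$. Being balanced, they then have every $w_k\in R^\mu$, so they span the bar complex of $R^\mu$.

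Now fix a nonzero peak. It has $\phi_\mu>0$. If it is the vertex between entries $k$ and $k+1$, then $w_k=1$ and $u_{k+1}=1$. If it is not a vertex, it lies inside an entry $uw$ with $u\neq1\neq w$. Merging the two entries at the peak is a bijection from tensors of the first kind to tensors of the second kind. So this graded piece is the cone of an isomorphism, and is acyclic.
\end{proof}

\section{The Factors in Affine Type}

Let $T$ be the free algebra on primitive generators $\theta_i$ of degree $e_i$. It has a unique symmetric form with $(\theta_i,\theta_j)=\delta_{ij}$ for which product and coproduct are adjoint. Its quotient by the radical of the form is the Nichols algebra \cite[Chapter 1]{Lu}.

Let $v_0^2$ be the monodromy of the Kummer sheaf of $\chi$, a primitive $n$th root of unity. Let $\B$ be the Nichols algebra at $v=v_0$. We also take the quotient of $T$ by the radical over $\C[[\hbar]]$, with $v=v_0e^\hbar$. This is free in each degree. Its reduction modulo $\hbar$ is a twisted bialgebra $\tB$ which surjects onto $\B$. We use two known facts about Hilbert series in variables $\y$.
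\begin{itemize}
\item For transcendental $v$, the Nichols algebra has Hilbert series $\prod(1-\y^\alpha)^{-\operatorname{mult}\alpha}$, over all positive roots \cite[33.1.3]{Lu}. So this is also $\Hilb(\tB)$.
\item The series $\Hilb(\B)/(1+y_i+\cdots+y_i^{n_i-1})$ is invariant under the $i$th simple reflection. This is Heckenberger's reflection theorem \cite{H,HS}. Condition \eqref{nondeg} says that his reflection is the simple reflection of $W$, and this preserves our braiding.
\end{itemize}

\begin{prop}\label{factors}
If $\mu$ is the slope of $\alpha\in\Phi^+$, then $\B^\mu=\C[\theta_\alpha]/(\theta_\alpha^{n_\alpha})$ with $\deg\theta_\alpha=\alpha$. Moreover $\theta_\alpha$ lifts to $\tB^\mu$, where $\theta_\alpha^{n_\alpha}\neq0$. If $\mu$ is the slope of $\alpha_0$, then coefficientwise
\begin{equation}
\sum_{j,\gamma}\dim\Ext^j_{\B^\mu,\gamma}\,t^j\y^\gamma\leq\prod_{m\geq1}(1+t\y^{m\alpha_0})^{r-1}.
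\end{equation}
For all other slopes, $\B^\mu=\C$.
\end{prop}

\begin{proof}
Taking logarithms in the second fact, we see that the $i$th reflection permutes the series $\Hilb(\B^\mu)$ on rays other than that of $e_i$, and that the series is $1$ on a ray which it moves out of $\Lambda^+$. Any $\gamma\in\Lambda^+\setminus\Z\alpha_0$ has $B(\gamma,e_i)>0$ for some $i$, and the $i$th reflection lowers its height. By induction, $\Hilb(\B^\mu)=1+\y^\alpha+\cdots+\y^{(n_\alpha-1)\alpha}$ on the ray of a real root $\alpha$, and $\Hilb(\B^\mu)=1$ on rays containing no root.

Fix $\alpha$ and put $N=n_\alpha$. In the algebra over $\C[[\hbar]]$, the elements of degree $\alpha$ satisfying the support condition for slope $\mu$ form a saturated submodule of rank one. Let $\theta$ generate it. Its reduction spans $\tB^\mu_\alpha$, so its image $\theta_\alpha$ spans $\B^\mu_\alpha$. The quantum binomial formula gives
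\begin{equation}
\Delta_{(\alpha,\ldots,\alpha)}\theta^m=\prod_{k=1}^m\frac{1-v^{2kQ(\alpha)}}{1-v^{2Q(\alpha)}}\cdot\theta^{\otimes m}.
\end{equation}
The scalar is a unit for $m<N$. So $\theta_\alpha^m\neq0$ for these $m$, which identifies $\B^\mu$. For $m=N$ the scalar has a simple zero at $\hbar=0$. If $\theta^N$ were divisible by $\hbar$, then $\theta^N/\hbar$ would map to a nonzero element of $\B^\mu$ of degree $N\alpha$, and there is none.

On the ray of $\alpha_0$ the twist is trivial, so $\tB^\mu$ and $\B^\mu$ are ordinary Hopf algebras. Their associated graded algebras for the powers of the augmentation ideal are primitively generated. Hence they are enveloping algebras of Lie algebras $\widetilde{\mathfrak l}$ and $\mathfrak l$ \cite{MM}, and $\widetilde{\mathfrak l}$ surjects onto $\mathfrak l$. The Poincar\'e--Birkhoff--Witt theorem gives $\dim\widetilde{\mathfrak l}_{m\alpha_0}=\operatorname{mult}(m\alpha_0)\leq r-1$. Finally, $\Ext_{\B^\mu}$ is bounded by the Lie algebra cohomology of $\mathfrak l$, hence by the exterior algebra on $\mathfrak l^*$.
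\end{proof}

Recall that the Ext algebra of $\C[\theta_\alpha]/(\theta_\alpha^{n_\alpha})$ is a free module over a polynomial ring on one class $\bar\xi_\alpha\in\Ext^2$ of degree $\alpha^*$. A basis consists of $1$ and a class in $\Ext^1$ of degree $\alpha$.

\section{A Class for Each Real Root}

\begin{prop}\label{class}
For $\alpha\in\Phi^+$, the kernel $\Xi_\alpha$ of $\Ext^2_\B\to\Ext^2_{\tB}$ in degree $\alpha^*$ is one-dimensional. It is spanned by a class $\xi_\alpha$ which restricts to $\bar\xi_\alpha$.
\end{prop}

\begin{proof}
Let $I$ be the kernel of $\tB\to\B$. Let $\mathcal Z\subset\tB$ be the subalgebra of right $\B$-coinvariants. Equivalently, $z\in\mathcal Z$ when $\Delta z$ has no term with right factor of degree $e_i$ for any $i$. The freeness theorem for a surjection of connected Hopf algebras says that $\tB\cong\mathcal Z\otimes\B$ as a left $\mathcal Z$-module (\cite[Theorem 4.7]{MM}; see \cite[Chapter 6]{HS} for the braided case). Hence $I=\mathcal Z_+\tB$, where $+$ denotes the augmentation ideal. Also $\Hilb(\mathcal Z)$ is $\prod_{\beta\in\Phi^+}(1-\y^{\beta^*})^{-1}$ times a series in $\y^{\alpha_0}$. So the degrees of $\mathcal Z$ lie in
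\begin{equation}
\Lambda^\sharp=\{\gamma: B(\gamma,\Lambda)\subset n\Z\}.
\end{equation}
By \eqref{nondeg}, no $e_i$ lies in $\Lambda^\sharp$.

For homogeneous $z\in\mathcal Z$, applying $\Delta$ shows that $\theta_iz-v_0^{B(e_i,\deg z)}z\theta_i$ lies in $\mathcal Z$. Its degree is not in $\Lambda^\sharp$, so it is zero. Thus $z$ commutes up to a scalar with every homogeneous element. By coassociativity the right factors of $\Delta z$ lie in $\mathcal Z$. A term of degree $(\gamma',e_i,\gamma'')$ in the double coproduct of $z$ would then put both $\gamma''$ and $e_i+\gamma''$ in $\Lambda^\sharp$. So there is no such term, and the left factors lie in $\mathcal Z$ too.

Hence $\mathcal Z$ is a twisted bialgebra. By Lemma \ref{slopes} it is generated by the $\mathcal Z^\mu\subset\tB^\mu$. On the ray of $\alpha$, its part of lowest positive degree is $\C\theta_\alpha^{n_\alpha}$, by Proposition \ref{factors} and the Hilbert series. It follows that
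\begin{equation}
I':=I\tB_++\tB_+I=\sum_\mu\mathcal Z^\mu_+\tB_+,\qquad I_{\alpha^*}=I'_{\alpha^*}+\C\theta_\alpha^{n_\alpha}.
\end{equation}
Let $\lambda$ be the functional on $\tB_{\alpha^*}$ which is $1$ on $\theta_\alpha^{n_\alpha}$ and vanishes on ordered products involving more than one slope. Multiplying an ordered product by $z\in\mathcal Z^\mu_+$ inserts $z$ in the factor of slope $\mu$, up to a scalar. If the result involves only the slope of $\alpha$ and the original product lay in $\tB_+$, its degree exceeds $\alpha^*$. So $\lambda$ vanishes on $I'$.

Therefore $(x,y)\mapsto\lambda(xy)$ descends to a cocycle $\xi_\alpha$ on $\B_+\otimes\B_+$. It takes the value $1$ on each $(\theta_\alpha^k,\theta_\alpha^{n_\alpha-k})$, so it restricts to the generator $\bar\xi_\alpha$. Any class in $\Xi_\alpha$ arises in the same way from a functional vanishing on $I'$, and it is trivial if the functional vanishes on $I$. So $\xi_\alpha$ spans $\Xi_\alpha$.
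\end{proof}

\chapter{Removing the Poles}

\section{Sheaves on the Plane}\label{plane}

We identify $\overline L$ with $\C$. Let $\rho:\C^{(\gamma)}\to\R^{(\gamma)}$ take the real part of each point of a divisor. The target is a product of closed Weyl chambers. It is divided into convex cells $\sigma_P$, one for each composition $P$ of $\gamma$. The cell $\sigma_P$ consists of clusters of degrees $\gamma_1,\ldots,\gamma_l$ at points $s_1<\cdots<s_l$. We use the following theorem of Kapranov and Schechtman, stated in Verdier dual form and graded by $\Lambda$.

\begin{thm}[{\cite[Chapters 2--4, in particular \S3.3]{KS}}]\label{KS}
The functor $R\rho_!$ takes perverse sheaves constructible for the diagonal stratification to sheaves in degree zero that are constant on cells. In particular, it is exact. On $\sigma_P$ it takes $\jmath_!\LL_\gamma[|\gamma|]\to R\jmath_*\LL_\gamma[|\gamma|]$ to the map $T_P\to T_P^*$ given by the bilinear form. The generization maps of $T_P^*$ are dual to multiplication. Thus $R\rho_!K_\gamma$ has stalks $\B_P^*$. The factorization of $K_\gamma$ across a vertical line corresponds to concatenation.
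\end{thm}

The description of $\jmath_!$ and $R\jmath_*$ holds equally over $\C[\hbar]/(\hbar^m)$ with $v=v_0e^\hbar$. Indeed, the stalk of $R\jmath_*$ on $\sigma_P$ is the sum of the stalks on the adjacent open cells, by d\'evissage from $m=1$. The stalk of $\jmath_!$ has a basis indexed by orderings of distinct points on $l$ vertical lines. It generizes by summing over perturbations weighted by monodromy, which is the iterated coproduct.

Suppose an open set $O\subset\R^{(\gamma)}$ meets each cell in a convex set. Filtering by skeleta shows that $R\Gamma_c(\rho^{-1}O,K_\gamma)$ is computed by the subcomplex of $\CC(\B)$ indexed by the cells which meet $O$. This is natural in $O$, and the difference of two nested such sets gives the quotient complex. In particular $H_c^j(\C^{(\gamma)},K_\gamma)=\Ext^j_{\B,\gamma}$.

Scaling contracts $\A^{(\gamma)}$ to the origin, and $K_\gamma$ is equivariant for the $n$th power of this action. So the costalk $i_0^!K_\gamma$ equals $R\Gamma_c(K_\gamma)$. The first has weights at least $|\gamma|$ and the second at most $|\gamma|$. Hence $H^j(i_0^!K_\gamma)$ is pure of weight $|\gamma|+j$, both for Frobenius (using Lemma \ref{lift} with $U=\A^1$) and in the sense of Hodge theory.

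\begin{lemma}\label{stable}
For $\gamma=\alpha^*$, the line $\Xi_\alpha\subset H^2(i_0^!K_\gamma)$ is Galois stable.
\end{lemma}

\begin{proof}
Let $\mathcal J$ be the $(m-1)$st symmetric power of the Kummer extension on $\mathbb G_m$. It is unipotent with one Jordan block, and contains the constant sheaf. The local system $\LL'=\LL_\gamma\otimes G_\gamma^*\mathcal J$ is defined over $L$ and contains $\LL_\gamma$. Over $\C$ it is the system attached to $v=v_0e^\hbar$ modulo $\hbar^m$. Inside the perverse sheaf $R\jmath_*\LL'[|\gamma|]$, form
\begin{equation}
\widetilde K=R\jmath_*\LL_\gamma[|\gamma|]\cap\jmath_{!*}\LL'[|\gamma|].
\end{equation}
It is defined over $L$ and contains $K_\gamma$. The stalk of $R\rho_!\widetilde K$ on $\sigma_P$ is the intersection of $\hbar^{m-1}T_P^*$ with the image of the form modulo $\hbar^m$. Take $m$ larger than the valuation of every nonzero elementary divisor of these forms. Then the stalk is $\tB_P^*$. So $\Xi_\alpha$ is the kernel of the Galois equivariant map $H^2_c(K_\gamma)\to H^2_c(\widetilde K)$.
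\end{proof}

We define $\lambda_\alpha$ to be $(-1)^{|\alpha^*|}$ times the eigenvalue of Frobenius on $\Xi_\alpha$. By purity, $|\lambda_\alpha|=q^{1+|\alpha^*|/2}$.

\section{A Koszul Complex}

We work over a finite extension $L'$ of $L$. Let $p\in U(L')$, with a chosen local coordinate, and let $\gamma=\alpha^*$. Since $n_i$ divides $\gamma_i$, there is a closed immersion
\begin{equation}
\iota:X_\dd\to X_{\dd+\gamma},\qquad(E_i,L_i)\mapsto\bigl(E_i+\gamma_ip,\ L_i((\gamma_i/n_i)p)\bigr).
\end{equation}
Let $V_p\subset X_\dd$ be the open set where no $E_i$ contains $p$. Along $\iota(V_p)$, the unit $w_p$ of \eqref{local} is canonically an $n$th power, because $n$ divides $Q_i\gamma_i$ and $B_{ij}\gamma_j$. The contributions of the other points are unchanged by $\iota$. This gives an isomorphism over $L'$,
\begin{equation}\label{away}
\iota^!K\cong K\otimes i_0^!K_\gamma\quad\text{on }V_p.
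\end{equation}
It depends only on the data near $p$.

\begin{lemma}\label{xi}
If $\iota$ is a composite of $m$ such maps at distinct points, then $\iota^!K$ lies in perverse degrees at least $2m$. For $m=1$ there is a unique morphism
\begin{equation}
\xi_p:\Xi_\alpha\otimes\iota_*K[-2]\to K
\end{equation}
whose adjoint on $V_p$ is induced by \eqref{away} and the inclusion $\Xi_\alpha\subset H^2(i_0^!K_\gamma)$.
\end{lemma}

\begin{proof}
By \eqref{local}, the first assertion reduces to one point, the origin of $\A^1$. Consider the finite map $a:\A^1\times\A^{(\dd)}\to\A^{(\dd+\gamma)}$ which adds the cluster $\gamma$ at a variable point. As $|\gamma|\geq2$, its image misses the squarefree locus. So $K$ has no subobject supported on this image, and $a^!K$ lies in perverse degrees at least $1$. By translation invariance, $a^!K$ is constant in the direction of simultaneous translation. Its $!$-restriction to the slice where the point is $0$ therefore lies in degrees at least $2$.

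It follows that a morphism $\xi_p$ is the same as a map of perverse sheaves $\Xi_\alpha\otimes K\to\mathcal P$, where $\mathcal P={}^pH^2\iota^!K$. Such a map is determined by its restriction to a dense open set, since $K$ has no quotient supported on the complement. Whether a given map extends from that open set can be checked over $\C$.

There we use mixed Hodge modules \cite{Sa}, applied to the sum of the Galois conjugates of $\LL$. The object $\mathcal P$ has weights at least $|\dd|+|\gamma|+2$. By \eqref{away} it is pure of this weight on $V_p$. Its subobject of this weight is semisimple and agrees with $\mathcal P$ on $V_p$. So it contains the intermediate extension $H^2(i_0^!K_\gamma)\otimes K$.
\end{proof}

Now fix a finite set $\Sigma=\{\beta_1,\ldots,\beta_k\}\subset\Phi^+$, in order of increasing slope, and distinct points $p_1,\ldots,p_k\in U(L')$. For $I\subset\{1,\ldots,k\}$, let $\beta_I^*=\sum_{j\in I}\beta_j^*$ and $\Xi_I=\bigotimes_{j\in I}\Xi_{\beta_j}$. Let $\iota_I:X_{\dd-\beta_I^*}\to X_\dd$ add $\beta_j^*$ at $p_j$ for each $j\in I$. Put
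\begin{equation}
Y_I=\Xi_I\otimes\iota_{I*}K[-2|I|],
\end{equation}
understood as zero if $\dd-\beta_I^*\notin\Lambda^+$. The maps $\xi_{p_j}$ give arrows $Y_I\to Y_{I\setminus j}$, forming a cube.

By Lemma \ref{xi} and base change, $\iota_J^!Y_I$ lies in perverse degrees at least $2|I\cup J|$. This has two consequences. First,
\begin{equation}\label{negative}
\operatorname{Hom}(Y_J,Y_I[-m])=0\quad\text{for }m>0.
\end{equation}
Second, a map $Y_J\to Y_I$ with $I\subset J$ is determined by its adjoint on a dense open set. Where the divisors avoid all the $p_j$, the two paths around a face of the cube insert the same classes at the same two points. So each face commutes up to the sign for reordering the two clusters. These signs form a cocycle on a contractible complex, so we may change the signs of edges to make every face anticommute.

We obtain a complex in the derived category, with $\bigoplus_{|I|=m}Y_I$ in position $-m$. A bounded complex in a triangulated category whose terms satisfy \eqref{negative} has a convolution, that is, an iterated cone \cite[\S1]{Or}. Let $Y$ be one; it is defined over $L'$. For every cohomological functor $h$ there is a spectral sequence
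\begin{equation}\label{ss}
E_1^{-m,j}=\bigoplus_{|I|=m}h^j(Y_I)\ \Longrightarrow\ h^{j-m}(Y),
\end{equation}
whose first differential is induced by the edges of the cube.

\section{The Cohomology of the Koszul Complex}

Define a power series with nonnegative coefficients by
\begin{equation}
M_\Sigma(t,\y)=\Bigl(\Hilb(\B)\prod_in_i\Bigr)^b\prod_{\alpha\in\Phi^+}(1+t\y^\alpha)\prod_{\alpha\in\Phi^+\setminus\Sigma}(1-t^2\y^{\alpha^*})^{-1}\prod_{m\geq1}(1+t\y^{m\alpha_0})^{r-1}.
\end{equation}

\begin{prop}\label{small}
The dimension of $H^j_c(X_{\dd,\overline L},Y)$ is at most the coefficient of $t^j\y^\dd$ in $M_\Sigma$.
\end{prop}

\begin{proof}
We cut $X_\dd(\C)$ into finitely many locally closed pieces, compute the second page of \eqref{ss} for compactly supported cohomology on each, and add the dimensions.

\emph{Step 1: reduction to the plane.} Choose $b$ disjoint properly embedded arcs in $U(\C)$, missing the $p_j$, whose complement is an open disc. Stratify $U^{(\dd)}$ by the degree $\dd_0$ in the disc and the degrees $\dd_1,\ldots,\dd_b$ on the arcs. Each stratum is contractible, so $X_\dd$ has $\prod n_i^b$ sheets above it, and $\iota_I$ matches up the sheets.

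Identify the disc with $\C$ by a homeomorphism, and a neighborhood of each arc with $\C$ so that the arc is vertical. By \eqref{local}, $K$ on a sheet is the external product of $K_{\dd_0}$ and the restrictions of the $K_{\dd_l}$ to the arcs. The lisse factor is trivial by contractibility. By Theorem \ref{KS}, the $l$th arc contributes $\B_{\dd_l}^*$ in degree zero.

Below we use $\xi_{p_j}$ only on the connected open set where the divisors avoid $p_j$. There it is the identity on the arcs, up to a nonzero scalar. So the sheets and arcs account for the first factor of $M_\Sigma$, and it remains to treat the plane. We choose the homeomorphism so that $p_1<\cdots<p_k$ are real and the chosen local coordinates are standard near them.

\emph{Step 2: a convex function.} Only finitely many slopes are relevant: those of $\Sigma$ and of the degrees at most $\dd$. Choose a continuous nondecreasing surjection $\psi:\R\to\R$ which takes each of these values $\mu$ on an interval $J_\mu$ of positive length. Arrange that $p_j$ is interior to $J_{\mu(\beta_j)}$. On $\R^{(\dd_0)}$, and on $\C^{(\dd_0)}$ through $\rho$, define
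\begin{equation}
\EE(\mathbf E)=\sum_i\sum_{s\in E_i}\int_0^s\bigl(\psi(u)-\mathbf c\cdot e_i\bigr)\,du.
\end{equation}
This is convex. A single cluster $\gamma$ attains its minimum $\EE_\gamma$ exactly on $J_{\mu(\gamma)}$, and $\EE_\gamma$ is additive along rays. In particular
\begin{equation}\label{shift}
\EE\circ\iota_I=\EE+\sum_{j\in I}\EE_{\beta_j^*}.
\end{equation}

If $(\gamma_1,\ldots,\gamma_l)$ is balanced of slope $\mu$, then summation by parts gives, on the closure of its cell,
\begin{equation}
\EE=\sum_{a=1}^l|\gamma_a|\int_0^{s_a}(\psi-\mu)+\sum_{a=1}^{l-1}\phi_\mu(\gamma_1+\cdots+\gamma_a)(s_{a+1}-s_a).
\end{equation}
The second sum is nonnegative. So the minimum is $\EE_{\gamma_1+\cdots+\gamma_l}$, and every minimizer has all its points in $J_\mu$.

Taking the lower convex hull writes any composition $P$ uniquely as a concatenation of balanced blocks with strictly increasing slopes. Let $\tau_\mu$ be the degree of the block of slope $\mu$, and call $\tau=(\tau_\mu)$ the type of $P$. The intervals $J_\mu$ increase with $\mu$, so the blocks can be minimized independently. Thus $\inf_{\sigma_P}\EE=\sum_\mu\EE_{\tau_\mu}=:\EE_\tau$. Every minimizer on $\overline{\sigma_P}$ has degree $\tau_\mu$ in $J_\mu$. In particular, a refinement of $P$ with the same infimum has the same type.

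The sets $\{\EE<u\}$ meet cells in convex sets. By Section \ref{plane}, the compactly supported cohomology of $K$ on $\{u_1\leq\EE<u_2\}$ is computed by the cells with infimum in $[u_1,u_2)$. If this interval contains no value $\EE_\tau$, the cohomology is zero. If it contains exactly one such value $u$, the complex is the sum over types with $\EE_\tau=u$ of $\bigotimes_\mu\CC^\mu(\B)_{\tau_\mu}$. By Lemma \ref{balanced} its cohomology is
\begin{equation}\label{gr}
\gr_u=\bigoplus_{\EE_\tau=u}\ \bigotimes_\mu\Ext_{\B^\mu,\tau_\mu}.
\end{equation}
By \eqref{shift}, the same description applies to each $Y_I$. We cut $\R$ into finitely many half-open intervals, each containing at most one of the values arising from all the $Y_I$. Their preimages under $\EE$ are our pieces.

\emph{Step 3: the first differential.} Let $\beta=\beta_j$, $p=p_j$ and $\mu=\mu(\beta)$. We claim that $\xi_p$ acts on each summand of \eqref{gr} as a nonzero multiple of multiplication by $\bar\xi_\beta$ in the factor of slope $\mu$.

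Fix a type $\tau$ with $\EE_\tau=u$, and a cocycle $x=x_-x_+$ of this type. Here $x_-$ is the product of the factors of slope at most $\mu$, and $x_+$ is the product of the rest. Choose $\eta>0$ with $[p-\eta,p+\eta]$ interior to $J_\mu$. Let $O$ be the open set of real divisors having the degree of $x_-$ to the left of $p-\eta$ and the degree of $x_+$ to the right of $p+\eta$. Put $O_w=O\cap\{\EE<w\}$. These sets meet cells in convex sets.

Each closed cell of type $\tau$ has a minimizer in $O$. If a refinement also has infimum $u$ on $O$, then this point is a local minimum of $\EE$ on the closure of the refined cell. By convexity it is a global one, so the refinement has type $\tau$. Hence for small $\epsilon$, $x$ is a cocycle in the complex of $O_{u+\epsilon}\setminus O_{u-\epsilon}$, and it maps to the given class in $\gr_u$.

Next choose an open interval $N\subset(p-\eta,p+\eta)$ around $p$, so small that $\EE<\EE_{\beta^*}+\epsilon/2$ on $N^{(\beta^*)}$. Then
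\begin{equation}
O_{u\pm\epsilon}\times N^{(\beta^*)}\subset\{\EE<u+\EE_{\beta^*}\pm\epsilon+\epsilon/2\},
\end{equation}
and the preimages of these open sets under $\iota$ are the $O_{u\pm\epsilon}$. Above the products, the sheaf $K$ factors. By Lemma \ref{xi}, $\xi_p$ is a multiple of the identity on the first factor times the costalk class $\xi_\beta$ on the second. The K\"unneth formula, and naturality for inclusions of pairs of open sets, show that $\xi_p(x)$ is a nonzero multiple of the concatenation $x_-\xi_\beta x_+$.

The components of $\xi_\beta$ on unbalanced compositions give cells of smaller infimum, so they disappear in $\gr_{u+\EE_{\beta^*}}$. The claim now follows from Lemma \ref{balanced} and Proposition \ref{class}.

\emph{Step 4: the count.} The first page of \eqref{ss} is therefore a direct sum of cubes, indexed by the types $\tau$ of degree $\dd_0$. The vertex $I$ carries the summand of \eqref{gr} in which $\beta_j^*$ has been subtracted from $\tau_{\mu(\beta_j)}$ for each $j\in I$.

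If $\tau_{\mu(\beta_j)}\geq\beta_j^*$ for some $j$, then every edge in direction $j$ is an isomorphism, and the cube is acyclic. Otherwise only the vertex $I=\emptyset$ is present. So on the second page, a root $\alpha\in\Sigma$ contributes $1+t\y^\alpha$, and any other real root contributes $(1+t\y^\alpha)/(1-t^2\y^{\alpha^*})$. Proposition \ref{factors} bounds the contribution of the imaginary ray. The product is the remaining part of $M_\Sigma$.
\end{proof}

\section{Proof of the Main Theorem}

We prove parts (a) and (b). Let $D_\Sigma=\prod_{\alpha\in\Sigma}(1-\lambda_\alpha\x^{\alpha^*})$. By \eqref{trace} and Lemma \ref{lift}, the coefficient of $\x^\dd$ in $D_\Sigma Z_\ba$ is $\pm\prod n_i^{1-|S|}$ times the trace of Frobenius on the virtual representation
\begin{equation}
V=\sum_{I,j}(-1)^{|I|+j}\,\Xi_I\otimes M^j_{\dd-\beta_I^*}.
\end{equation}
Let $\nu$ run over the distinct eigenvalues of Frobenius on these spaces, and let $m_\nu\in\Z$ be the multiplicity of $\nu$ in $V$. Choose a large prime $e$ such that the $\nu^e$ are distinct and $U(\F_{q^e})$ is nonempty. Let $L'$ be the unramified extension of $L$ of degree $e$. By Hensel's lemma $U(L')$ is infinite, so we can construct $Y$ over $L'$.

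By \eqref{ss}, the restriction of $V$ to $L'$ is the alternating sum of the $H^j_c(Y)$. Moreover $H^j_c(Y)$ is filtered by subquotients of the $\Xi_I\otimes M^{j-|I|}_{\dd-\beta_I^*}$, so its weights are at most $|\dd|+j+k$. Since the $\nu^e$ are distinct, each $\nu^e$ occurs at least $|m_\nu|$ times in $\bigoplus_jH^j_c(Y)$. Hence
\begin{equation}
|\operatorname{tr}(\mathrm{Frob},V)|\leq\sum_\nu|m_\nu|\,|\nu|\leq\sum_jq^{(|\dd|+j+k)/2}\dim H^j_c(Y).
\end{equation}
Proposition \ref{small} now shows that $D_\Sigma Z_\ba$ is majorized, coefficient by coefficient, by
\begin{equation}\label{majorant}
q^{|\Sigma|/2}\,M_\Sigma(\sqrt q,\sqrt q\,\x).
\end{equation}

The domain $\Omega$ is the union of the open polydiscs $|x_i|<q^{-1/2}y_i$, where $y_i>0$ and $\y^{\alpha_0}<1$. Fix such a $\y$. Then $\sum\operatorname{mult}(\alpha)\y^\alpha$ converges, by the description of the roots in Section 1.4. So $\Sigma=\{\alpha\in\Phi^+:q\y^{\alpha^*}\geq1\}$ is finite. Every infinite product in $M_\Sigma(\sqrt q,\y)$ then converges, including
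\begin{equation}
\Hilb(\B)\leq\prod_{\alpha\in\Phi^+}(1+\y^\alpha+\cdots+\y^{(n_\alpha-1)\alpha})\prod_{m\geq1}(1-\y^{m\alpha_0})^{1-r}.
\end{equation}
The product $D/D_\Sigma$ converges absolutely as well. Distinct real roots are not proportional, so the zeroes of $D$ are simple. This proves (a). The curve enters \eqref{majorant} only through the exponent $b$, which proves (b).

\chapter{The Quadratic Case}

\section{The Functional Equations}

In this chapter we assume the hypotheses of Theorem \ref{main}(c), and write $i\sim j$ for adjacent vertices. Let $\chi_f$ be the quadratic character attached to $f\in F^*$, and let $L_U(x,\chi_f)$ be its Euler product over $U$.

First we simplify the coefficients. By the Hasse--Davenport relation, the factor
\begin{equation}
\bigl((-1)^{\deg p-1}\chi_p(u_i\,d\varpi/\omega)\bigr)^{\gamma_i}
\end{equation}
of $H_p$ is the local root number of $\chi_{f_i}$, multiplied by $\varepsilon^{\gamma_i\deg p}$ for a fixed sign $\varepsilon$. The global root number is $1$, and $a_i$ determines the parity of $\deg E_i$. So the product of these factors over $U$ is a sign depending only on $a_i$. Removing it from $Z_\ba$, we may take
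\begin{equation}\label{quad}
H_p=h_\gamma(\kappa_p)\prod_{i<j,\ i\sim j}\chi_p(u_i)^{\gamma_j}.
\end{equation}
The Hilbert symbol $(f_i,f_j)_p$ equals $\chi_p(u_i)^{\gamma_j}\chi_p(u_j)^{\gamma_i}$. By Hilbert reciprocity, reordering the vertices changes each $Z_\ba$ only by a constant sign.

We will need the local functional equations \cite[Proposition 2.2.1]{W1}. Fix $\gamma_j$ for $j\neq i$, and put $A=\sum_{j\sim i}\gamma_j$ and $\lambda(X)=\sum_{\gamma_i}h_\gamma(\kappa_p)X^{\gamma_i}$. If $A$ is odd, let $P(X)=\lambda(X)$ and $A'=A-1$. If $A$ is even, let $P(X)=(1-X)\lambda(X)$ and $A'=A$. Then $P$ is a polynomial, and with $|p|=q^{\deg p}$,
\begin{equation}\label{localfe}
P(X)=(|p|^{1/2}X)^{A'}P(|p|^{-1}X^{-1}).
\end{equation}
Let $\sigma_i$ send $x_i$ to $q^{-1}x_i^{-1}$, send $x_j$ to $q^{1/2}x_ix_j$ for $j\sim i$, and fix the other variables. These maps generate an action of $W$ which preserves $\Omega\cap(\C^*)^r$.

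\begin{prop}\label{fe}
For each $i$, the span of the $Z_\ba$ is spanned by functions satisfying $Z(\x)=\Gamma(x_i)Z(\sigma_i\x)$, where $\Gamma$ is a nonzero rational function depending on $Z$.
\end{prop}

\begin{proof}
Order the vertices with $i$ last. Then \eqref{quad} depends on $E_i$ but not on $f_i$. Since $\operatorname{Pic}(U)=0$, each $E_i$ comes from $2^{|S|}$ classes $f_i$, which differ by units. The units modulo squares embed in $F_S^*/F_S^{*2}$, as a subgroup which is its own annihilator under the Hilbert symbol.

By Fourier inversion in $a_i$, the span is therefore generated by the following series. Fix the $a_j$ for $j\neq i$ and a unit $m$, and sum $\chi_m(E_i)H$ over all $E_i$ and all $(E_j,f_j)$ in the fixed classes.

Fix the $(E_j,f_j)$ and let $f=m\prod_{j\sim i}f_j$. Up to a constant, the sum over $E_i$ is $L_U(x_i,\chi_f)$ times finitely many polynomials $P(\pm x_i^{\deg p})$. The exponents $A'$ are even, so the signs do not affect \eqref{localfe}. The complete L-function satisfies
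\begin{equation}
L(x,\chi_f)=(q^{1/2}x)^{2g-2+\deg\mathfrak f}L(q^{-1}x^{-1},\chi_f),
\end{equation}
and a place $p\in U$ divides the conductor $\mathfrak f$ exactly when $A$ is odd. So replacing $x_i$ by $q^{-1}x_i^{-1}$ and multiplying by $\Gamma(x_i)(q^{1/2}x_i)^{\sum_{j\sim i}\deg E_j}$ returns the same sum. Here $\Gamma$ depends only on $g$ and on the class of $f$ at $S$, which is fixed.

Thus the two sides of the asserted equation have the same Taylor coefficients in the variables other than $x_i$. Both are meromorphic by Theorem \ref{main}(a), so they agree.
\end{proof}

\section{The Natural Boundary}

Put $\y=\sqrt q\,\x$. Take $m=1$ and $a_j=1$ in the proof of Proposition \ref{fe}. The resulting series restricts on the $x_i$ axis to the zeta function of $U$. By Theorem \ref{main}(a), it must have a pole along the hypersurface $y_i=q^{-1/2}$.

By Proposition \ref{fe}, $\sigma_i$ permutes the polar divisors of the vector $(Z_\ba)$, apart from those on which $x_i$ is constant. Every positive real root is reached from a simple root by simple reflections that pass only through positive roots. Hence $(Z_\ba)$ has a pole along $\y^\alpha=q^{-1/2}$ for every $\alpha\in\Phi^+$. The only factor of $D$ that can vanish on this divisor is the one indexed by $\alpha$. So $\lambda_\alpha=q^{|\alpha|+1}$.

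Finally, let $\y_0$ satisfy $|\y_0^{\alpha_0}|=1$, and fix $\alpha\in\Phi^+$. On the curve $\y=e^z\y_0$, the equation $\y^{\alpha+m\alpha_0}=q^{-1/2}$ has a solution with $z=O(1/m)$. For large $m$ this point lies in $\Omega$, provided $|\y_0^\alpha|>q^{-1/2}$. We can arrange this inequality, since a root $\alpha\leq\alpha_0$ and the root $\alpha_0-\alpha$ satisfy $|\y_0^\alpha\,\y_0^{\alpha_0-\alpha}|=1$. So infinitely many polar divisors meet every neighborhood of $\y_0$, and no meromorphic continuation across $\y_0$ exists. This completes the proof of Theorem \ref{main}.

\section{The Weighted Fourth Moment}

Take the root system $\widetilde D_4$, with the central vertex first. Fix the class $a$ at that vertex, and sum over the classes at the four outer vertices. Up to the constant factor $2^{4|S|}$, the resulting series is
\begin{equation}\label{D4}
\sum_{(E,f),\ f\in aF_S^{*2}}x_1^{\deg E}\,P_{E,f}(x_2,\ldots,x_5)\prod_{j=2}^5L_U(x_j,\chi_f).
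\end{equation}
By the local functional equations, $P_{E,f}$ is a polynomial, equal to $1$ when $E$ is squarefree. Let $w(E,f)$ be its value at $x_j=q^{-1/2}$.

\begin{cor}\label{moment}
Let $F$ be any function field over $\F_q$ with $q\equiv1\bmod4$, and suppose $\operatorname{Pic}(U)=0$. There are quasi-polynomials $R_1,R_2,\ldots$ such that, for every $N\geq1$ and $\epsilon>0$,
\begin{equation}
\sum_{\substack{(E,f),\ \deg E=d\\ f\in aF_S^{*2}}}w(E,f)\,L_U(q^{-1/2},\chi_f)^4=\sum_{m=1}^NR_m(d)\,q^{\left(\frac12+\frac1{2m}\right)d}+O\Bigl(q^{\left(\frac12+\frac1{2N+2}+\epsilon\right)d}\Bigr).
\end{equation}
\end{cor}

\begin{proof}
Set $x_2=\cdots=x_5=q^{-1/2}$ in \eqref{D4}. A real root with central coordinate $m$ contributes the factor $1-q^{m+1}x_1^{2m}$ to $D$, and there are finitely many such roots for each $m\geq0$. By Theorem \ref{main}, the series is meromorphic for $|x_1|<q^{-1/2}$, with poles only where $x_1^{2m}=q^{-m-1}$ for some $m\geq1$. Cauchy's theorem gives the formula.
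\end{proof}

For $F=\F_q(t)$ and monic polynomials, this expansion is due to Diaconu, Pa\c{s}ol and Popa \cite{DPP}, who expected it to extend to other global fields.

\end{document}
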